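# Spontaneous unmixing near shear flows: inviscid damping has no rate in Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonlinear inviscid damping for the 2D Euler equations in a periodic channel is known for perturbations that are small in a Gevrey class. It has been open whether the decay of the velocity persists for perturbations that are small only in a high Sobolev space. We show that no algebraic decay estimate persists. For every $s$ and every large $T$ we construct smooth perturbations, small in $H^s$, which mix and then unmix: at time $T$ the vorticity returns to its initial value, up to an arbitrarily small relative error in $L^2$. For Couette flow on $\mathbb T\times\mathbb R$ the revived velocity has size independent of $T$. There, for any prescribed rate of decay, a generic smooth solution violates that rate.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\|\cdot\|$ be the $L^2$ norm. A perturbation $u$ of the shear flow $(U(y),0)$, with vorticity $\omega=\partial_xu^y-\partial_yu^x$, obeys
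$$\partial_t\omega+U\partial_x\omega-U''u^y+u\cdot\nabla\omega=0,\qquad u=\mathsf B\omega .\tag{1.1}$$
We consider two settings.

* *The cylinder:* $\mathbb T\times\mathbb R$, with $U(y)=y$.
* *The channel:* $\mathbb T\times[-1,1]$, with $U$ smooth and non-constant, and $U''=0$ near the walls.

In both settings fix $0<r_0<r_1<r_2<1$ with $\operatorname{supp}U''\subset[-r_0,r_0]$. For compactly supported $\omega$ with zero integral, $\mathsf B\omega$ is the divergence-free $L^2$ field with curl $\omega$, tangent to the walls, whose $x$-average vanishes above and below $\operatorname{supp}\omega$. Other normalizations in the channel differ by a Galilean transformation, which does not change $\|u^y\|$.

### Previous results

For the linearization at Couette flow, or at a spectrally stable monotone flow [WZZ], finite Sobolev regularity gives
$$\|u^y(t)\|\lesssim\langle t\rangle^{-2}.\tag{1.2}$$
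Bedrossian and Masmoudi [BM] proved (1.2) for the nonlinear equation on the cylinder, for data small in a Gevrey class of index less than 2. Ionescu and Jia [IJ1] treated Couette flow in the channel. Masmoudi and Zhao [MZ] and Ionescu and Jia [IJ2] treated stable monotone flows with $U''=0$ near the walls. He, Iyer and Zhao [HIZ] recently allowed Gevrey perturbations of Couette flow that reach the walls and vanish there to infinite order.

Below Gevrey regularity the following was known.

* Damping fails in $H^s$ for $s<3/2$, because of steady states and travelling waves [LZ, CL]. This obstruction is absent for $s>3/2$ [LZ].
* Deng and Masmoudi [DM] found data, small in a norm just weaker than Gevrey 2, for which $\|\langle\partial_x\rangle^{9000}\omega(T)\|$ becomes large. This rules out uniform regularity of the vorticity profile, but it does not rule out (1.2).
* Loss of regularity can coexist with damping. This happens in a linearized echo model [DZ] and for Vlasov–Poisson [Lu].
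* Guo and Luo [GL] proved (1.2) up to time $c\varepsilon^{-1/2}$ for localized data of size $\varepsilon$ in $H^s$, $s>2$. They list as open whether damping persists globally without regularity of the profile.

### New results

**Theorem 1.** *In either setting, let $s\in\mathbb N$, $0<\delta<\frac12$ and $\alpha>0$. For every sufficiently large $T$ there is a smooth $\omega_{\rm in}$, with zero integral and support in $\{|y|\le r_2\}$, such that*
$$\|\omega_{\rm in}\|_{H^s}\le\delta,\qquad \|u^y(T)\|\ge T^{-\alpha}.$$
*Moreover, with $C$ independent of $T$,*
$$\begin{gathered}\|\omega(T)-\omega_{\rm in}\|\le\delta\|\omega_{\rm in}\|,\qquad \|u^y(T)-u^y(0)\|\le\delta\|u^y(0)\|,\\ \|u(t)\|\le\delta\|u^y(0)\|\quad\text{for }C\le t\le T-C.\end{gathered}\tag{1.3}$$

Thus the damping estimates of [BM, IJ1, IJ2, MZ] become false, for every flow they cover, if the Gevrey norm is replaced by any Sobolev norm. They remain false if $t^{-2}$ is weakened to any negative power of $t$.

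**Theorem 2.** *On the cylinder, given $s$ and $\delta$, there is $c>0$ with the following property. For every $\varepsilon_0>0$ and every sufficiently large $T$ there is $\omega_{\rm in}\in C_c^\infty$, with zero integral, such that (1.3) holds and*
$$\|u(0)\|_{H^{s+1}}\le\varepsilon_0,\qquad\|u^y(T)\|\ge c\,\varepsilon_0 .$$

The last theorem concerns individual solutions as $t\to\infty$. For $s\in\{2,3,\dots,\infty\}$, let $\mathcal X^s$ be the space of divergence-free fields in $H^{s+1}(\mathbb T\times\mathbb R)$. Let $\mathcal X_1^s$ be the space obtained by adding the norm $\int\langle y\rangle|\omega|$, which is the localization assumed in [BM].

**Theorem 3.** *Consider Couette flow on the cylinder.*

*(a) Let $\varrho(t)>0$ tend to $0$, however slowly. For a residual set of data in $\mathcal X^s$, $\ \limsup_{t\to\infty}\|u^y(t)\|/\varrho(t)=\infty$.*

*(b) For a residual set of data in $\mathcal X^s_1$, $\ \limsup_{t\to\infty}t^{1+\alpha}\|u^y(t)\|=\infty$ for every $\alpha>0$.*

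These sets are dense, so they contain arbitrarily small data. We do not construct a single solution with $\limsup\|u^y(t)\|>0$, so convergence without any rate remains possible. We also do not treat Gevrey classes of index above 2.

### The mechanism

Take Couette flow on the time interval $[-\Lambda,\Lambda]$, and put $z=x-ty$, $\theta=\Lambda y$. The wave $\varepsilon\cos(\theta-z)$ equals $\varepsilon\cos x$ at $t=-\Lambda$. A mode $e^{i(kz+m\theta)}$ produces appreciable velocity only near its Orr critical time $m\Lambda/k$.

Vorticity of size $1/\Lambda$ in the modes $(k,0)$ gives the fluid a kick $\theta\mapsto\theta+A(z)$ near $t=0$. The wave becomes $\varepsilon\operatorname{Re}(e^{i\theta}w)$, with $w=e^{-iz-iA}$. For $0\le b<1$ we choose
$$A=-2\arg(1+be^{2iz}),\qquad w=e^{iz}\frac{b+e^{-2iz}}{1+be^{-2iz}}=be^{iz}+(1-b^2)\sum_{j\ge0}(-b)^je^{-i(2j+1)z}.\tag{1.4}$$
With this Blaschke factor, every term but the first has its critical time in the past. The first term gives $\varepsilon b\cos x$ at $t=\Lambda$, and $b$ may be close to 1.

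The kick is itself produced as an echo of earlier kicks, smaller by a factor $1/(\varepsilon\Lambda)$, and so on. Further small kicks cancel all unwanted echoes. This gives approximate solutions of arbitrarily high order (Sections 3 and 4).

Echo chains can amplify errors faster than any power of $\Lambda$, so we do not use stability of the Cauchy problem. We show instead that the approximate flow has no conjugate points (Section 5). We then correct it through a two-point boundary value problem in time, which costs only a power of $\Lambda$ (Section 6).

Echoes go back to [GOM], and echo chains are studied in [BM, Be, DM, DZ]. High-order approximate solutions are used for instability in [G]. The link between the pressure Hessian and the absence of conjugate points appears in [Br, Mi]. The compactness behind Step 3 of Lemma 6.1 underlies [EMP].

## 2. Reduction to a rescaled statement

Let $\Lambda\to\infty$. Let $\varepsilon$ and $L$ depend on $\Lambda$ so that, for some fixed $\gamma>0$,
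$$\varepsilon+\frac1L+\frac1{\varepsilon\Lambda}\lesssim\nu^{10},\qquad L\le\Lambda,\qquad\nu:=\Lambda^{-\gamma}.\tag{2.1}$$
Then $1/\Lambda\lesssim\varepsilon\nu^{10}\lesssim\nu^{20}$ and $\log\Lambda\lesssim1/\nu$. Implicit constants never depend on $\Lambda$ or on time.

We work on $\mathbb T\times\mathbb R$ or $\mathbb T\times[-L,L]$, with
$$V(y)=LU(y/L),\qquad a=V',\qquad\Sigma_i=\mathbb T\times[-r_iL,r_iL].$$
After reflecting $x$ if necessary, $U'>0$ on a compact interval $I_0\subset(-r_0,r_0)$. Fix smooth functions $\chi_0,b_0$ supported inside $I_0$, with $0\le\chi_0\le1$, $0\le b_0\le b_*<1$, and $\chi_0=1$ near $\operatorname{supp}b_0$. Put
$$\chi=\chi_0(y/L),\qquad b=b_0(y/L),\qquad\omega_*=\varepsilon\chi\cos x,\qquad\ell(t)=1+\Lambda-|t|.$$

**Proposition 2.1.** *Let $s\ge3$. For large $\Lambda$, equation (1.1) with shear $V$ has a smooth solution on $[-\Lambda,\Lambda]$, with zero integral and support in $\Sigma_2$, such that*
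$$\|\omega(-\Lambda)-\omega_*\|_{H^s}=o(\varepsilon\sqrt L),\tag{2.2}$$
$$\|\omega(\Lambda)-\omega_*\|^2\le\varepsilon^2L\Big(4\pi\int\chi_0^2(1-b_0)+o(1)\Big),\tag{2.3}$$
$$\|u(t)\|\lesssim\varepsilon\sqrt L\,(\ell(t)^{-1}+\nu),\qquad\|\nabla u(t)\|_{L^\infty}\lesssim\varepsilon.\tag{2.4}$$

**Proof of Theorems 1 and 2.** We may assume $s\ge3$. Take $\Lambda=T/2$, and choose $\chi_0\not\equiv0$ and $b_0$ with $\int\chi_0^2(1-b_0)\le\frac{\delta^2}{16}\int\chi_0^2$.

The map $\omega\mapsto u^y$ has norm at most 1 on $L^2$. It sends $\omega_*$ to $\varepsilon\chi\sin x$, up to an error $o(\varepsilon\sqrt L)$. Hence the proposition gives (1.3) after a shift of time.

For an integer $K\ge1$, the function $\omega(t-\Lambda,Kx,Ky)$ solves (1.1) with shear $V(Ky)/K$. It still satisfies (1.3), and for this solution
$$\|\omega_{\rm in}\|_{H^s}+\|u(0)\|\lesssim\varepsilon K^s\sqrt{L/K},\qquad\|u^y(T)\|\asymp\varepsilon K^{-1}\sqrt{L/K}.\tag{2.5}$$
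For Theorem 1 take $K=L=\lfloor\Lambda^\beta\rfloor$ and $\varepsilon=L^{-s-1}$, with $0<(s+2)\beta<\min(\alpha,1)$. For Theorem 2 take $K=1$, $L=\Lambda^{1/2}$ and $\varepsilon=c'\varepsilon_0L^{-1/2}$, with $c'$ small. Both choices satisfy (2.1). ∎

**Proof of Theorem 3.** Solutions with data in $\mathcal X^s$ are global. By the energy estimate, $u(t)\in L^2$ depends continuously on the datum. So for each $n$ the set of data with $\|u^y(t)\|>n\varrho(t)$ for some $t>n$ is open. By Baire's theorem it suffices to show that this set is dense. For (b) we use $\varrho=t^{-1-\alpha}$ with $\alpha$ rational.

Smooth compactly supported divergence-free fields are dense in both spaces. Let $u_1$ be such a field. Let $u_2$ be a solution satisfying (2.5), moved to height $Y$ by the symmetry $(x,y)\mapsto(x-Yt,y-Y)$. Let $u$ be the solution with datum $u_1+u_2(0)$. Then $q=u-u_2$ satisfies
$$\partial_tq+(y\partial_x+u\cdot\nabla)q+(q^y,0)+q\cdot\nabla u_2+\nabla P=0,$$
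$$-\Delta P=2\partial_xq^y+\operatorname{div}\operatorname{div}(q\otimes u+u_2\otimes q).$$

We use the weight $\varpi=e^{-|y-Y|/2}$. Since $q^y$ has zero $x$-average, only the nonzero $x$-modes $P_{\ne}$ of the pressure enter the weighted energy identity. Their Green's functions are $e^{-|k||y|}/2|k|$, so
$$\|\varpi P_{\ne}\|\lesssim(1+\|u\|_{L^\infty}+\|u_2\|_{L^\infty})\|\varpi q\|.$$
Velocities are bounded by the conserved $L^1\cap L^\infty$ norms of their vorticities. Gronwall's inequality therefore gives $\|\varpi q(T)\|\lesssim e^{C_1T-Y/2}$. Here $C_1$ depends only on bounds for those norms and for $\|\nabla u_2\|_{L^\infty}$.

Take $Y=(4C_1+4)T$. Then $q(T)$ is $O(e^{-T})$ in $L^2(|y-Y|\le Y/2)$. Also $u_2^y(T)$ is $O(e^{-T})$ in $L^2$ outside this strip, because it decays exponentially away from its vorticity. Hence $\|u^y(T)\|\ge\frac12\|u_2^y(T)\|$ for large $T$.

For (a), take $u_2$ from Theorem 2, with $\varepsilon_0$ small and then $T$ large.

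For (b), take $L=\lfloor\Lambda^\beta\rfloor$, $K=L^3$ and $\varepsilon=L/\Lambda$, with $\beta$ small. Then $C_1$ is independent of $T$, and $u_2(0)\to0$ in any prescribed Sobolev norm. Moreover
$$\int\langle y\rangle|\omega_2(0)|\lesssim T\varepsilon L/K\lesssim1/L,\qquad\|u_2^y(T)\|\gtrsim T^{-1-3\beta}.$$
Choosing $3\beta<\alpha$ completes the proof. ∎

The rest of the paper proves Proposition 2.1.

## 3. Profiles, and the ends of the time interval

A *profile* is a function $F(\tau,z,\theta,y)$, smooth in $(z,\theta,y)\in\mathbb T^2\times\mathbb R$ and supported in $y\in LI_0$. We write $F=\sum F_ne_n$, where $n=(k,m)$ and $e_n=e^{i(kz+m\theta)}$. Thus $F_0$ is the mean in $(z,\theta)$, and we put $F^*=F-F_0$. We write $\bar F$ for the mean in $\theta$, and $\tilde F=F-\bar F$. Set
$$\{F,G\}=F_zG_y-F_yG_z,\qquad[F,G]=F_zG_\theta-F_\theta G_z .$$

For profiles, $F=O(\eta)$ means that $F$ and all its derivatives in $\partial_z,\partial_\theta,L\partial_y$ are bounded by constants times $\eta$. Equivalently $F_n\prec\eta$, where this notation means
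$$\sup_y|(L\partial_y)^iF_n|\le C_{ij}\langle n\rangle^{-j}\eta\quad\text{for all }i,j.$$

We will use finitely many iteration steps and a large truncation order $J$. Constants may depend on both. An error is *negligible* if it is $O(\Lambda^{-M})$, where $M$ can be made arbitrarily large by increasing these two numbers. Since all derivatives are controlled, losing finitely many of them in each step is harmless.

Given a phase $\sigma=V(y)+d(\tau,z,y)$, we evaluate profiles at $z=x-\tau V(y)$, $\theta=\Lambda\sigma$. Then $\partial_x$ and $\partial_y$ become the commuting operators
$$D_1=\partial_z+\Lambda\sigma_z\partial_\theta,\qquad D_2=\partial_y-\tau a\partial_z+\Lambda(\sigma_y-\tau a\sigma_z)\partial_\theta .$$
Put $D^2=D_1^2+D_2^2$. We use $u=\nabla^\perp\psi=(-\psi_y,\psi_x)$. A vorticity profile $F$ and a stream function profile $\Phi$ give a solution of (1.1) if
$$\begin{gathered}F_\tau+\Lambda\sigma_\tau F_\theta+\{\Phi,F\}+\Lambda\Phi_\theta\{\sigma,F\}+\Lambda F_\theta\{\Phi,\sigma\}-V''D_1\Phi=0,\\ D^2\Phi=F.\end{gathered}\tag{3.1}$$

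The three bracket terms add up to $D_2(FD_1\Phi)-D_1(FD_2\Phi)$. Their mean is $\partial_y(FD_1\Phi)_0$, which equals $\partial_y^2(D_1\Phi\,D_2\Phi)_0$ when $F=D^2\Phi$. So the mean of the first equation in (3.1) follows from
$$\partial_\tau\Phi_0+(D_1\Phi\,D_2\Phi)_0=0.\tag{3.2}$$
The same holds up to negligible errors if $D^2\Phi-F$ is negligible.

On nonzero modes we invert $D^2$ by
$$\mathcal N=\mathcal A^{-1}\sum_{j<J}(1-D^2\mathcal A^{-1})^j,\qquad D^2\mathcal N=1-(1-D^2\mathcal A^{-1})^J,\tag{3.3}$$
where $\mathcal A$ is a leading part of $D^2$, specified below. The operator $\mathcal N$ is local in $y$.

**Lemma 3.1.** *Let $F^1=O(\varepsilon)$ have zero mean, and let $\varphi^1(y)=O(\varepsilon/\Lambda)$. Suppose that $|\tau_1|\le\nu\Lambda$, or else that $|\tau_1|\le2\Lambda$ and $F^1$ is independent of $\theta$. Put $h=\langle\tau\rangle^{-1}$.*

*For $\tau$ between $0$ and $\tau_1$ there are $F,\Phi,d$ solving (3.1) up to negligible errors, with $F=F^1+\partial_y^2\varphi^1$ and $d=0$ at $\tau=\tau_1$. They satisfy*
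$$F=F^1+O(\varepsilon\nu^{10}),\qquad\Phi_0=\varphi^1+O(\varepsilon^2h^2),\qquad d=O(\varepsilon h),$$
$$D_1^iD_2^j\Phi=O(\varepsilon h^{2-j})\qquad(1\le i+j\le2).\tag{3.4}$$

*Proof.* Take $\mathcal A=\Lambda^2a^2\partial_\theta^2$ on modes with $m\ne0$, and $\mathcal A=(1+a^2\tau^2)\partial_z^2$ on modes with $m=0$, $k\ne0$. The operator $D^2$ preserves both classes of modes.

The unknowns are $F^*,\varphi,d$. Put $F=F^*+\partial_y^2\varphi$ and $\Phi=\mathcal NF^*+\varphi$, and consider
$$\begin{aligned}\partial_\tau F^*&=-\big(\{\Phi,F\}+\Lambda\Phi_\theta\{\sigma,F\}+\Lambda F_\theta\{\tilde\Phi,\sigma\}-V''D_1\Phi\big)^*,\\ \partial_\tau\varphi&=-(D_1\Phi\,D_2\Phi)_0,\qquad\partial_\tau d=-\{\bar\Phi,\sigma\}.\end{aligned}\tag{3.5}$$
Normalize the unknowns as
$$Z=\Big(\frac{F^*}\varepsilon,\ \frac{\varphi}{\varepsilon(h^2+\Lambda^{-1})},\ \frac dh\Big).$$
Suppose $Z=O(1)$. Since $h\gtrsim1/\Lambda$, we have (3.4) and
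$$\bar\Phi=O(\varepsilon h^2+\varepsilon/\Lambda),\qquad\bar\Phi_z=O(\varepsilon h^2),\qquad\tilde\Phi=O(\varepsilon/\Lambda^2).$$
The three right sides of (3.5) are therefore
$$O\big(\varepsilon^2(h^2+\Lambda^{-1})+\varepsilon h^2/L\big),\qquad O(\varepsilon^2h^3),\qquad O(\varepsilon h^2).$$
Their integrals from $\tau_1$ to $\tau$ are $O(\varepsilon\nu^{10})$, $O(\varepsilon^2h^2)$ and $O(\varepsilon h)$.

These bounds hold term by term, and $\mathcal N$ is polynomial in the derivatives of $d$. So the integrated system has the form $Z=Z^1+\mathcal P(Z)$, with $Z^1=O(1)$. Here $\mathcal P$ is a finite sum of multilinear maps, each taking $O(1)$ arguments to $O(\nu^{10})$. Successive Picard iterates thus differ by $O(\nu^{10j})$ at step $j$. A late iterate solves (3.5) up to negligible errors and has the stated bounds.

It remains to check that $D^2\Phi-F$ is negligible. On modes with $m=0$, the operator $1-D^2\mathcal A^{-1}$ gains a factor $1/L$. Modes with $m\ne0$ occur only when $|\tau_1|\le\nu\Lambda$. On these it gains $\varepsilon+\langle\tau\rangle/\Lambda\lesssim\nu$, because $d=O(\varepsilon h)$. Now use (3.3). ∎

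## 4. The middle of the time interval

Let $t\in I=[t_-,t_+]$, where $t_\pm=\pm(1-\nu)\Lambda$. In this section $\tau=t$ and $\sigma=V$, so $z=x-tV$ and $\theta=\Lambda V$. Put
$$\mu_n=m\Lambda-kt,\qquad\rho_n=(k^2+\mu_n^2)^{1/2}\quad(n\ne0),\qquad\rho_0=\Lambda .$$
Call $n$ *resonant* if $|m|<|k|$, and in that case put $t_n=m\Lambda/k$. For all $n$,
$$1\le\rho_n\lesssim\Lambda\langle n\rangle,\qquad\int_I\rho_n^{-2}dt\lesssim1,\qquad\int_I\rho_n^{-1}dt\lesssim\log\Lambda .\tag{4.1}$$
If $n$ is not resonant, then $\rho_n\ge\nu\Lambda$ on $I$.

On the mode $n$ we have $D^2=-k^2+(\partial_y+ia\mu_n)^2$. Take $\mathcal A=-(k^2+a^2\mu_n^2)$ in (3.3). Then $1-D^2\mathcal A^{-1}$ gains a factor $1/L$.

We encode the solution in one profile $f=F^*+\Lambda\Phi_0$, and extend $\mathcal N$ to the zero mode as multiplication by $\Lambda^{-1}$. Thus
$$\Phi=\mathcal Nf,\qquad F=f^\sharp:=f^*+\Lambda^{-1}\partial_y^2f_0 .$$
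By (3.1) and (3.2), the residual we must make negligible is
$$E(f)=\partial_tf-V''\partial_z\mathcal Nf+Q(f,f),$$
where
$$Q(f,g)=\Lambda a[\mathcal Nf,g]+\{\mathcal Nf,g^\sharp\}^*+\Lambda(D_1\mathcal Nf\,D_2\mathcal Ng)_0 .$$
The leading part of $Q$ is $Q_0(f,g)=\Lambda a[\mathcal A^{-1}f^*,g]$.

### 4.1. Bilinear estimates

Write $f\in X(\eta)$ if $f_n(t)\prec\eta\rho_n(t)/\Lambda$ on $I$. Such a profile has velocity $O(\eta/\Lambda)$. Note that $O(\eta/\Lambda)\subset X(\eta)\subset O(\eta)$.

Write $E\in Y(\eta)$ if
$$\int_I\sup_y|(L\partial_y)^iE_n|\,\frac\Lambda{\rho_n}\,dt\le C_{ij}\langle n\rangle^{-j}\eta\quad\text{for all }i,j .$$
By (4.1), such an $E$ is $O(\eta)$ in $L^1_t$.

**Lemma 4.1.** *Let $f\in X(\eta)$ and $g=O(\eta')$. Then*
$$Q(f,g),\ Q_0(f,g)\in Y(\eta\eta'\log\Lambda),\qquad V''\partial_z\mathcal Nf\in Y(\eta/L).$$
*If also $g\in X(\eta')$, then $(Q-Q_0)(f,g)\in Y(\eta\eta'L^{-1}\log\Lambda)$.*

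*Proof.* For $n\ne0$ we have $(\mathcal Nf)_n\prec\eta/(\Lambda\rho_n)$. With $\mathcal N-\mathcal A^{-1}$ in place of $\mathcal N$ we gain a further factor $1/L$. The bound on the linear term follows from $V''=O(1/L)$ and (4.1).

Consider the interaction of the modes $n$ of $f$ and $n'$ of $g$, and put $n''=n+n'$. We multiply by the weight $\Lambda/\rho_{n''}$. Powers of $\langle n\rangle$ and $\langle n'\rangle$ are absorbed by the rapid decay.

For the first term of $Q$, use
$$[e_n,e_{n'}]=-(km'-k'm)e_{n''},\qquad\Lambda(km'-k'm)=k\mu_{n''}-k''\mu_n .$$
The weighted interaction is at most $\eta\eta'(|k|/\rho_n+|k''|/\rho_{n''})$, which integrates to $\eta\eta'\log\Lambda$. This also covers $Q_0$, and the difference of the two gains $1/L$.

The second term contributes $\eta\eta'/(L\rho_n\rho_{n''})$ if $n\ne0$, and $\eta\eta'/(L\rho_{n''})$ if $n=0$.

The third term contributes $\eta\eta'/\rho_n^2$ in general, and $\eta\eta'/(\Lambda\rho_n)$ if $g\in X(\eta')$. We conclude by (4.1) and $L\le\Lambda$. ∎

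### 4.2. Kicks

Let $\chi_*(t)$ be a smooth cutoff that vanishes near $t_-$, equals 1 for $t\ge t_-+\nu\Lambda$, and satisfies $|\chi_*'|\lesssim1/(\nu\Lambda)$. Let $H=O(\eta)$ be a time-independent profile with only resonant modes. Define
$$p^0[H]=\chi_*\frac{H_{zz}}{\pi\Lambda},\qquad p[H]=\chi_*\sum_{j<J}\mathcal V^j\frac{H_{zz}}{\pi\Lambda},\qquad\mathcal Vc=\int_{t_-}^tV''\partial_z\mathcal Nc\,dt' .$$
By (4.1), $\mathcal V$ maps $O(1)$ to $O(1/L)$. Hence, for large $J$,
$$\begin{gathered}p[H]=O(\eta/\Lambda),\qquad p[H]-p^0[H]\in X(\eta/L),\\ (\partial_t-V''\partial_z\mathcal N)p[H]\in Y\Big(\frac{\eta\log\Lambda}{\nu\Lambda}\Big).\end{gathered}\tag{4.2}$$
In the last expression the sum telescopes, and the main remaining term is the one containing $\chi_*'$. Directly from the definitions,
$$Q_0(p^0[H],g)=\sum_n\kappa_n'\,[H_ne_n,g],\qquad\kappa_n'(t,y)=\frac{\chi_*(t)\,a}{\pi(1+a^2(t-t_n)^2)}.\tag{4.3}$$

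Define $A$ and $w$ by (1.4), with $b=b(y)$. The function $A$ is odd in $z$, so $\partial_z^{-1}A$ is well defined. The *main kick* is
$$p_A=p[\partial_z^{-1}A],\qquad p_A^0=p^0[\partial_z^{-1}A].$$
Put
$$\kappa(t,y)=\int_{t_-}^t\frac{\chi_*a\,dt'}{\pi(1+a^2t'^2)}=\mathbf 1_{t>0}+O(\langle t\rangle^{-1}),\qquad W=\varepsilon\chi\cos(\theta-z-\kappa A).$$
Then $Q_0(p_A^0,g)=\kappa'A\,g_\theta$, and so $\partial_tW+Q_0(p_A^0,W)=0$. The profiles before and after the kick are
$$W^-=\varepsilon\chi\cos(\theta-z),\qquad W^+=\varepsilon\chi\operatorname{Re}(e^{i\theta}w).$$

We claim that
$$W\in X(\varepsilon/\nu).\tag{4.4}$$
Only the modes $n=(k,1)$ with $|k|\ge2$, and their conjugates, need checking, and only when $\rho_n(t)<\Lambda/2$. In that case $t$ has the sign of $k$, and $|t|\ge\Lambda/(2|k|)$. Hence $W_n(t)-W_n^{\operatorname{sgn}k}\prec\varepsilon/\Lambda$. But $W_n^-=0$ for $k\le-2$, and $W_n^+=0$ for $k\ge2$ by (1.4). This proves (4.4).

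Suppose that $H=O(\eta)$ and $f-W=O(\varepsilon\nu^j)$ with $j\le9$. Then
$$(\partial_t-V''\partial_z\mathcal N)p[H]+Q(p[H],f)-Q_0(p^0[H],W)\in Y(\eta\varepsilon\nu^{j-1}).\tag{4.5}$$
To see this, write the quadratic part as $Q(p,f-W)+(Q-Q_0)(p,W)+Q_0(p-p^0,W)$, and apply Lemma 4.1, (4.2) and (4.4).

### 4.3. Cancelling unwanted echoes

The next lemma shows that additional small kicks can remove any error without exciting a mode at its critical time.

**Lemma 4.2.** *Let $E\in Y(\eta)$ be real and supported in $y\in\operatorname{supp}b$. There are real profiles $H$ and $g$, also supported there, such that:*

* *$H=O(\eta/\varepsilon)$ is time-independent and has only resonant modes;*
* *$g=O(\eta)$, $\ g\in X(\eta/\nu)$, and $g(t_-)=0$;*
* *$\partial_tg+Q_0(p_A^0,g)+Q_0(p^0[H],W)+E\in Y(\eta\nu)$.*

*Proof.* We may put $\chi=1$. Let $\Theta_\kappa g(z,\theta)=g(z,\theta-\kappa A)$. For $H=O(\eta/\varepsilon)$, the expression in the last item vanishes when $g$ is replaced by
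$$\hat g(t)=-\int_{t_-}^t\Theta_{\kappa(t)-\kappa(t')}\Big(E(t')+\sum_n\kappa_n'(t')[H_ne_n,W(t')]\Big)dt'=O(\eta).\tag{4.6}$$
We choose $H$ so that each resonant mode of $\hat g$ nearly vanishes at its critical time.

*Step 1: values at critical times.* Call $n$ *low* if $|n|\le1/(4\nu)$. By rapid decay, the other modes are smaller than any power of $\nu$, relative to the size of the profile.

For low resonant $n$, consider the window $|t-t_n|\le\nu^2\Lambda$. It lies in $I\cap\{\chi_*=1\}$. Distinct critical times of such modes, which include $0$, are at least $16\nu^2\Lambda$ apart. The following statements hold up to errors $O(1/(\nu^2\Lambda))=O(\nu^{18})$, including derivatives in $L\partial_y$:

* $\kappa_n'\,dt$ has mass 1 in its window and mass 0 outside it;
* $\kappa=\mathbf 1_{t>0}$ on every window not centred at $0$.

Fix a low resonant $n'$, and consider the contribution of $H_n$ to $-\hat g_{n'}(t_{n'})$, up to these errors.

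If $t_n>t_{n'}$, it is zero. If $t_n=t_{n'}\ne0$, it is zero because the $n'$ coefficient of $[e_n,\cdot\,]$ vanishes when $n$ and $n'$ are parallel. If $t_n=t_{n'}=0$, it is zero because $[e_n,W]$ has zero $\theta$-mean, and $\Theta_\kappa$ preserves $\theta$-means.

For $t_n<t_{n'}$, we use the preservation of $\theta$-means again when $t_{n'}=0$. When $t_n=0$, we use that $\Theta_\kappa$ commutes with $[e_n,\cdot\,]$. The total contribution is then
$$(\mathcal MH)_{n'}=\begin{cases}\displaystyle\sum_{t_n<t_{n'}}[H_ne_n,W^-]_{n'},&t_{n'}\le0,\\[3mm] \displaystyle\sum_{t_n<0}\big(\Theta_1[H_ne_n,W^-]\big)_{n'}+\sum_{0\le t_n<t_{n'}}[H_ne_n,W^+]_{n'},&t_{n'}>0.\end{cases}$$
Thus
$$\hat g_{n'}(t_{n'})-R_{n'}+(\mathcal MH)_{n'}\prec\eta\nu^{18},$$
where $R_{n'}\prec\eta$ is the contribution of $E$. Put $R_{n'}=0$ for all other $n'$.

*Step 2: solving $(\mathcal MH)_{n'}=R_{n'}$ for all resonant $n'$.* By reality it suffices to take $k'>0$.

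Suppose $m'\le0$. The modes of $W^-$ are $\pm(1,-1)$, and only $n=(k'+1,m'-1)$ has $t_n<t_{n'}$. The equation is
$$-\tfrac\varepsilon2(k'+m')H_{(k'+1,m'-1)}=R_{n'} .$$
Since $k'+m'\ge1$, this determines $H_n\prec\eta/\varepsilon$ for all $t_n<0$.

Now suppose $m'=m+1\ge1$, so that $k'\ge m+2$. The first sum in $\mathcal MH$ is already known and is $O(\eta)$. We move it to the right side. By (1.4), the modes of $W^+$ are $\pm(j,1)$ with $j\le1$. The mode $n=(k'-j,m)$ always satisfies $0\le t_n<t_{n'}$. The mode $n=(k'+j,m+2)$ never does, because $\frac{m+2}{k'+1}>\frac{m+1}{k'}$.

Write $H^{(m)}=\sum_{k>m}H_{(k,m)}e^{ikz}$, and let $P_{\ge j}$ be the projection onto $z$-frequencies at least $j$. The equations become
$$P_{\ge m+2}\big(w\,\partial_zH^{(m)}-m\,w_zH^{(m)}\big)=R^{(m)},\qquad m\ge0 .$$
Here $R^{(m)}$ is known, has frequencies at least $m+2$, and is $O(\eta\varepsilon^{-1}\langle m\rangle^{-j})$ for every $j$. A solution is
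$$H^{(m)}=P_{\ge m+1}\Big(w^m\,\partial_z^{-1}\big(\bar w^{\,m+1}R^{(m)}\big)\Big),$$
where $\bar w=1/w$ is the complex conjugate of $w$.

Indeed, $\bar w$ has frequencies at least $-1$, so $\bar w^{m+1}R^{(m)}$ has zero mean and its antiderivative is periodic. Before projection, the expression solves $w\,\partial_zH-mw_zH=R^{(m)}$ exactly. The part removed by the projection contributes only frequencies at most $m+1$. Finally, $|w|=1$, so derivatives of $w^{\pm m}$ grow only polynomially in $m$. Hence $H=O(\eta/\varepsilon)$.

*Step 3: conclusion.* Let $S_n=\hat g_n(t_n)$ for low resonant $n$, and $S_n=0$ otherwise. Then $S=O(\eta\nu^{18})$. Put $g=\hat g-\chi_*S$. The resulting error is
$$-\chi_*'S-Q_0(p_A^0,\chi_*S)\in Y(\eta\nu^{16}).$$

By the equation and Lemma 4.1, $\partial_tg\in Y(\eta\log\Lambda)$. For low resonant $n$ we have $g_n(t_n)=0$, and $\rho_n$ increases with $|t-t_n|$. Integrating from $t_n$ gives $g_n(t)\prec\eta\log\Lambda\cdot\rho_n(t)/\Lambda$. For nonresonant $n$ we use $\rho_n\ge\nu\Lambda$. For $n$ that is not low we use rapid decay. Hence $g\in X(\eta/\nu)$. ∎

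### 4.4. Iteration

Apply Lemma 3.1 with $\tau=t+\Lambda$, $\tau_1=2\Lambda$, $F^1=\varepsilon\chi\cos z$ and $\varphi^1=0$. We call the result the *free wave*. In the variables of this section it is
$$f^{\rm free}=F^*(t+\Lambda,z-\theta,y)+\Lambda\Phi_0 .$$
Its modes are $(k,-k)$. They are nonresonant, and on them the two definitions of $\mathcal N$ agree. So $E(f^{\rm free})$ is negligible. On $I$, the difference $f^r=f^{\rm free}-W^-$ is $O(\varepsilon\nu^{10})$ and lies in $X(\varepsilon\nu^9)$.

**Lemma 4.3.** *There is a real profile $f$ on $I$, equal to $f^{\rm free}$ at $t_-$, such that $E(f)$ is negligible in $L^1_t$ and*
$$f-W=O(\varepsilon\nu^8),\qquad f-p_A^0\in X(\nu^8).\tag{4.7}$$

*Proof.* Put $E'(f)=E(f)-E(f^{\rm free})$. At each step $f-f^{\rm free}$ will be supported in $\operatorname{supp}b$. So will $E'(f)$, because all the operators are local in $y$.

Start with $f=W+f^r+p_A$. It satisfies (4.7), and in fact $f-W=O(\varepsilon\nu^{10})$. Its error $E'(f)$ is the sum of the expression (4.5) for the main kick and
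$$-V''\partial_z\mathcal N(W-W^-)+Q(W+f^r,f)-Q(f^{\rm free},f^{\rm free}).$$
In these two quadratic terms the first argument is in $X(\varepsilon/\nu)$ and the second is $O(\varepsilon)$. By Lemma 4.1 and (4.5) with $j=9$, we get $E'(f)\in Y(\varepsilon\nu^8)$.

Now suppose that (4.7) holds and that $E'(f)\in Y(\eta)$, with $\eta\le\varepsilon\nu^8$. Apply Lemma 4.2 to $E'(f)$, and put $f^{\rm new}=f+g+p[H]$. We have $p[H]\in X(\eta/\varepsilon)$ and $p[H]=O(\eta\nu^{10})$, so $f^{\rm new}$ satisfies (4.7).

The error $E'(f^{\rm new})$ is the sum of the following terms.

| Term | Class |
|---|---|
| The error in Lemma 4.2 | $Y(\eta\nu)$ |
| The expression (4.5) for $H$ and $f^{\rm new}$ | $Y(\eta\nu^7)$ |
| $-V''\partial_z\mathcal Ng$ | $Y(\eta\nu^9)$ |
| $(Q-Q_0)(p_A^0,g)$ | $Y(\eta\nu^8)$ |
| $Q(f-p_A^0,g)$ | $Y(\eta\nu^7)$ |
| $Q(f,p[H])$ | $Y(\eta\nu^9)$ |
| $Q(g,f^{\rm new})$ | $Y(\eta\nu^8)$ |

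The last five bounds follow from Lemma 4.1, using $f\in X(1)$ and $f^{\rm new}=O(\varepsilon)$. Each step therefore gains a factor $\nu$, and finitely many steps prove the lemma. ∎

## 5. The approximate flow

### 5.1. Assembly

On $[-\Lambda,t_-]$ use the free wave. On $I$ use Lemma 4.3. On $[t_+,\Lambda]$ use Lemma 3.1 with $\tau=t-\Lambda$, $\tau_1=-\nu\Lambda$ and
$$F^1(z,\theta,y)=f^*(t_+,z-\theta,\theta,y),\qquad\varphi^1=f_0(t_+)/\Lambda .$$

This gives functions $\omega$ and $\psi$ of $(t,x,y)$, supported in $\Sigma_0$, with $\omega$ continuous in time. Their $H^j$ norms are $O(\Lambda^{j+1})$. Given $j$ and $M$, we can arrange that $\Delta\psi-\omega$ is $O(\Lambda^{-M})$ in $L^\infty_tH^j$, and that the error in the vorticity equation is $O(\Lambda^{-M})$ in $L^1_tH^j$.

The bounds (2.2) and (2.4), for $\omega$ and $\nabla^\perp\psi$, follow from Lemma 3.1 and (4.7). At $t=\Lambda$,
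$$\omega=\varepsilon\chi\operatorname{Re}\big(e^{ix}B(x-\Lambda\sigma)\big)+O(\varepsilon\nu^8),\qquad B(z)=e^{-iz}w(z).$$
The function $|B-1|^2=2-2\operatorname{Re}B$ has mean $2(1-b)$. Since $\sigma_y\gtrsim1$, one integration by parts in $y$ shows that its other Fourier modes contribute $o(L)$ to $\iint\chi^2|B(x-\Lambda\sigma)-1|^2$. This gives (2.3).

Next we make the relation between vorticity and stream function exact. Replace $\psi$ by its piecewise linear interpolant in time, on a uniform mesh of size $\asymp\Lambda^{-M/2}$. By the equation, $\omega$ varies by $O(\Lambda^{C_j-M/2})$ in $H^{j-1}$ on each cell. So does the original $\Delta\psi$, and hence so does the original $\psi$ in $H^{j+1}$, by Poincaré's inequality. For the interpolant, $\partial_t\Delta\psi$ is the cell average of $\partial_t\omega$, up to $O(\Lambda^{-M/2})$. Its residual is therefore $O(\Lambda^{C_j-M/2})$ in $L^\infty_tH^{j-2}$.

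From now on $\psi$ denotes the interpolant. Put
$$v=(V,0)+\nabla^\perp\psi,\qquad D_t=\partial_t+v\cdot\nabla,\qquad\Omega=\operatorname{curl}v,\qquad r=D_t\Omega .$$
We have shown that, for any given $s$ and $N$, we can arrange
$$\|r\|_{L^\infty_tH^s}\lesssim\Lambda^{-N},\tag{5.1}$$
with $\Delta\psi$ and $\nabla^\perp\psi$ satisfying (2.2)–(2.4). The residual $r$ has zero integral and support in $\Sigma_0$.

### 5.2. Absence of conjugate points

Let $\Gamma_t$ be the flow of $v$, with $\Gamma_{-\Lambda}=\mathrm{id}$. Let $G=D_tv$ be the acceleration. It is supported in $\Sigma_0$.

**Lemma 5.1.** *Let $N$ and then $\Lambda$ be large. There is $c=c(b_*)>0$ such that, along every trajectory and for every $\zeta\in H_0^1((-\Lambda,\Lambda);\mathbb R^2)$,*
$$\int\big(|\zeta'|^2+\zeta\cdot\nabla G(t,\Gamma_t)\zeta\big)\,dt\ge c\int|\zeta'|^2dt.\tag{5.2}$$
*Moreover $|\nabla^j\Gamma_t^{\pm1}|\lesssim\Lambda^{C_j}$ for $j\ge1$, with $C_j$ independent of $N$.*

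*Proof.* We have
$$\operatorname{curl}G=r,\qquad\operatorname{div}G=2a\psi_{xx}+2\psi_{xy}^2-2\psi_{xx}\psi_{yy}.$$
We use the standard logarithmic estimate: if $Z$ is supported in $\Sigma_0$ and $\|Z\|_{H^3}\lesssim\Lambda^C$, then
$$\|\nabla Z\|_{L^\infty}\lesssim\log\Lambda\,\big(\|\operatorname{div}Z\|_{L^\infty}+\|\operatorname{curl}Z\|_{L^\infty}\big)+\Lambda^{-10}.$$
It follows from the Calderón–Zygmund bound in $L^p$ with $p=\log\Lambda$, and Bernstein's inequality. The changes caused by the time interpolation are negligible below.

For $t\notin I$, (3.4) gives $\|\nabla G\|_{L^\infty}\lesssim\varepsilon\ell^{-2}\log\Lambda$. By Hardy's inequality, these times contribute $o(1)\int|\zeta'|^2$ to the second term of (5.2).

For $t\in I$, put
$$\psi_A=\mathcal A^{-1}p_A^0=\frac{\chi_*\partial_z^{-1}A}{\pi\Lambda(1+a^2t^2)},\qquad P=\frac{2a\psi_A}{1+a^2t^2}.$$
By (4.7), the nonzero modes of $\mathcal Nf-\psi_A$ are $\prec\nu^8/(\Lambda\rho_n)$. Also
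$$|\psi_{xy}|\lesssim\frac{\nu^8+\langle t\rangle^{-1}}\Lambda,\qquad|\psi_{yy}|\lesssim\varepsilon,\qquad|\Delta P-2a\partial_x^2\psi_A|\lesssim\frac1{L\Lambda\langle t\rangle^2}.$$
By (4.1) it follows that $\int_I\|\operatorname{div}G-\Delta P\|_{L^\infty}dt\lesssim\nu^7/\Lambda$. Applying the logarithmic estimate to $G-\nabla P$ gives
$$\int_I\|\nabla G-\Xi\|_{L^\infty}dt\lesssim\frac{\nu^6}\Lambda,\qquad\Xi=\frac{2a\chi_*A_z}{\pi\Lambda(1+a^2t^2)^2}\begin{pmatrix}1&-at\\-at&a^2t^2\end{pmatrix}.$$
Since $|\zeta(t)|^2\le\Lambda\int|\zeta'|^2$, we may replace $\nabla G$ by $\Xi$ at a cost $o(1)\int|\zeta'|^2$.

Along a trajectory, $\dot z=-(\partial_y+\Lambda a\partial_\theta)\mathcal Nf$ and $\dot y=\partial_z\mathcal Nf$. Because $\psi_A$ does not depend on $\theta$, (4.7) and (4.1) show that $z$ and $y$ vary by $o(1)$ over $I$. So we may freeze them in $\Xi$, again at a cost $o(1)\int|\zeta'|^2$.

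We have $|\Xi|\lesssim\Lambda^{-1}\langle t\rangle^{-2}$ and $|\zeta(t)-\zeta(0)|^2\le|t|\int|\zeta'|^2$. So we may also replace $\zeta(t)$ by $\zeta(0)$, at a cost $O(\Lambda^{-1/2})\int|\zeta'|^2$. With $z$ and $y$ frozen,
$$\int_I\Xi\,dt=\frac{A_z}\Lambda\,\mathrm{Id}+o(\Lambda^{-1}),\qquad A_z=-4\operatorname{Re}\frac{be^{2iz}}{1+be^{2iz}}\ge-\frac{4b_*}{1+b_*}.$$
Finally, $|\zeta(0)|^2\le\frac\Lambda2\int|\zeta'|^2$. This proves (5.2) with any $c<\frac{1-b_*}{1+b_*}$.

The same bounds give $\int\ell\,\|\nabla G\|_{L^\infty}dt\lesssim1$. The matrix $\mathsf M=\nabla\Gamma_t$ solves $\mathsf M''=(\nabla G)\mathsf M$. So $e=|\mathsf M|+\ell|\mathsf M'|$ satisfies $e'\le(2/\ell+\ell|\nabla G|)e$, and hence $|\mathsf M|\lesssim\Lambda^4$. The inverse obeys the same bound, since $\det\mathsf M=1$. Higher derivatives follow by induction, from Duhamel's formula with propagator $\mathsf M(t)\mathsf M(t')^{-1}$ and the polynomial bounds on $\nabla^jv$. ∎

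## 6. From the approximate flow to an exact solution

Call a map *polynomially bounded* if its norm is $\lesssim\Lambda^C$, where $C$ depends on the Sobolev indices but not on $N$.

For $j\in\mathbb Z$, let $\mathcal E^j$ consist of the elements of $H^j$ with zero integral and support in $\Sigma_2$. Let $\mathcal Q$ consist of the elements of $L^2_t\mathcal E^s$ supported in $\Sigma_0$. The following maps are polynomially bounded for every $j\in\mathbb Z$.

* The map $\mathsf B$, from $\mathcal E^j$ to $H^{j+1}$ of a unit neighbourhood of $\Sigma_2$. This is interior elliptic regularity; the $x$-average costs a factor $L$.
* The transport operator $\mathsf S(t,t')g=g\circ\Gamma_{t'}\circ\Gamma_t^{-1}$ on $\mathcal E^j$. This follows from Lemma 5.1 and duality. Outside $\Sigma_0$ the flow preserves each horizontal line.
* The map $\mathcal Kg=-\mathsf Bg\cdot\nabla\Omega$, from $\mathcal E^j$ to $\mathcal E^{j+1}$. Its values are supported in $\Sigma_0$.

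The function $\Delta\psi+g$ solves (1.1) exactly when
$$D_tg+\mathsf Bg\cdot\nabla g=\mathcal Kg-r.\tag{6.1}$$
We do not prescribe the initial value of $g$.

**Lemma 6.1.** *There is a polynomially bounded linear map $q\mapsto g_q$, from $\mathcal Q$ to $L^\infty_t\mathcal E^s$, such that $D_tg_q=\mathcal Kg_q+q$. The initial value $g_q(-\Lambda)$ is smooth and supported within distance 2 of $\Sigma_1$.*

*Proof. Step 1: the two-point problem.* Consider the fields $\zeta(t)$ that are divergence-free and tangent to the walls, with $\zeta\circ\Gamma\in H_0^1((-\Lambda,\Lambda);L^2)$. They form a Hilbert space with norm $\|D_t\zeta\|_{L^2_{t,x,y}}$. By (5.2), integrated over trajectories, and the Lax–Milgram lemma, there is a unique $\zeta$ in this space such that
$$\iint D_t\zeta\cdot D_t\xi+(\zeta\cdot\nabla G)\cdot\xi=-\iint\mathsf Bq\cdot\xi$$
for every $\xi$ in the space.

The field $u=D_t\zeta-\zeta\cdot\nabla v$ is divergence-free, and $q\mapsto u\in L^2_{t,x,y}$ is polynomially bounded. Direct differentiation gives
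$$D_tu+u\cdot\nabla v=D_t^2\zeta-\zeta\cdot\nabla G .$$
Test with $\xi=\nabla^\perp\phi$, where $\phi\in C_c^\infty$. We find that $g_0=\operatorname{curl}u$ solves
$$D_tg_0+u\cdot\nabla\Omega=q .$$

Next test with $\xi=(\xi^x(t,y),0)$ supported outside $\Sigma_0$. It follows that the $x$-average of $\zeta^x$ is affine in $t$ there. It vanishes at both endpoints, so it is zero. Therefore the $x$-average of $u$ vanishes outside $\Sigma_0$.

*Step 2: compact support.* Let $\chi_1(y)$ be a cutoff equal to 1 on $\Sigma_1$ and supported within distance 1 of it. Put $g_1=\chi_1g_0\in L^2_t\mathcal E^{-1}$. Since $v\cdot\nabla\chi_1=0$,
$$D_tg_1=\mathcal Kg_1+q+q_1,\qquad q_1=(\mathsf Bg_1-u)\cdot\nabla\Omega .$$
Inside $\Sigma_1$ the field $\mathsf Bg_1-u$ is harmonic and has zero $x$-average. It is therefore exponentially small on $\Sigma_0$, and
$$\|q_1\|_{\mathcal Q}\lesssim\Lambda^Ce^{-cL}\|q\|_{\mathcal Q}.$$
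Also $D_tg_1=q-u\cdot\nabla\Omega$ lies in $L^2$. So $g_1$ has an initial value $g_{\rm in}\in\mathcal E^{-1}$, and $q\mapsto g_{\rm in}$ is polynomially bounded.

*Step 3: regularity.* Let $g_{\rm in}^\lambda$ be a mollification of $g_{\rm in}$ at scale $\lambda\le1$. Then $\|g_{\rm in}-g_{\rm in}^\lambda\|_{H^{-2}}\lesssim\lambda\|g_{\rm in}\|_{H^{-1}}$. Put
$$e(t)=\mathsf S(t,-\Lambda)(g_{\rm in}-g_{\rm in}^\lambda),\qquad\mathcal Tg=\int_{-\Lambda}^t\mathsf S(t,t')\mathcal Kg(t')\,dt',\qquad g_2=g_1-\sum_{i=0}^{s+1}\mathcal T^ie .$$
Then $g_2(-\Lambda)=g_{\rm in}^\lambda$, and
$$(D_t-\mathcal K)g_2=q+\mathcal Rq,\qquad\mathcal Rq=q_1+\mathcal K\mathcal T^{s+1}e .$$
Both $\mathcal T$ and $\mathcal K$ gain one derivative. Hence $\|\mathcal R\|_{\mathcal Q\to\mathcal Q}\lesssim\Lambda^C(e^{-cL}+\lambda)$. Take $\lambda=\Lambda^{-C-1}$. Then $\|\mathcal R\|\le\frac12$ for large $\Lambda$.

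By Duhamel's formula, $g_2-\mathcal Tg_2$ is polynomially bounded in $L^\infty_t\mathcal E^s$. Starting from the bound in $\mathcal E^{-1}$ and gaining one derivative at a time, the same follows for $g_2$. We obtain $g_q$ by applying this construction to $(1+\mathcal R)^{-1}q$. ∎

**Proof of Proposition 2.1.** Let $q\in\mathcal Q$ with $\|q\|_{\mathcal Q}\le2\|r\|_{\mathcal Q}$. Let $\tilde g_q$ solve the forced Euler-type equation
$$D_t\tilde g+\mathsf B\tilde g\cdot\nabla\tilde g=\mathcal Kg_q+q,\qquad\tilde g(-\Lambda)=g_q(-\Lambda).$$
After composition with $\Gamma_t$, the derivative $D_t$ becomes $\partial_t$. The remaining advecting field is divergence-free, and its $H^{s+1}$ norm near $\Sigma_2$ is $\lesssim\Lambda^C\|\tilde g\|_{H^s}$.

If $N$ in (5.1) is large in terms of $s$, the standard $H^s$ energy estimate and a continuity argument give a solution on $[-\Lambda,\Lambda]$ with
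$$\|\tilde g_q\|_{L^\infty_tH^s}\lesssim\Lambda^C\|q\|_{\mathcal Q}.$$
Outside $\Sigma_0$ its support moves vertically by less than 1, so it stays in $\Sigma_2$.

The difference $e_q=\tilde g_q-g_q$ vanishes initially and solves $D_te_q=-\mathsf B\tilde g_q\cdot\nabla\tilde g_q$. For two sources $q$ and $q'$,
$$(D_t+\mathsf B\tilde g_{q'}\cdot\nabla)(e_q-e_{q'})=-\mathsf B(e_q-e_{q'}+g_{q-q'})\cdot\nabla\tilde g_q-\mathsf B\tilde g_{q'}\cdot\nabla g_{q-q'} .$$
The $H^{s-1}$ energy estimate, in the same coordinates, gives
$$\|e_q-e_{q'}\|_{L^\infty_tH^{s-1}}\lesssim\Lambda^{C-N}\|q-q'\|_{\mathcal Q}.$$

The operator $\mathcal K$ regains the lost derivative, and $e_0=0$. So for large $N$ the map $q\mapsto-r+\mathcal Ke_q$ is a contraction of the ball $\|q\|_{\mathcal Q}\le2\|r\|_{\mathcal Q}$. At its fixed point,
$$\mathcal Kg_q+q=\mathcal K\tilde g_q-r,$$
so $g=\tilde g_q$ solves (6.1).

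Increasing $N$ if necessary, we have $\|g\|_{L^\infty_tH^s}\lesssim\Lambda^{-10}$. Hence $\omega=\Delta\psi+g$ is an exact solution that satisfies (2.2)–(2.4). Its initial value is smooth, so the solution is smooth. This proves Proposition 2.1, and with it Theorems 1–3. ∎

## References

[Be] J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity, *Tunis. J. Math.* 3 (2021).

[BM] J. Bedrossian, N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, *Publ. Math. IHÉS* 122 (2015).

[Br] Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, *J. Amer. Math. Soc.* 2 (1989).

[CL] Á. Castro, D. Lear, Traveling waves near Couette flow for the 2D Euler equation, *Comm. Math. Phys.* 400 (2023).

[DM] Y. Deng, N. Masmoudi, Long-time instability of the Couette flow in low Gevrey spaces, *Comm. Pure Appl. Math.* 76 (2023).

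[DZ] Y. Deng, C. Zillinger, Echo chains as a linear mechanism: norm inflation, modified exponents and asymptotics, *Arch. Ration. Mech. Anal.* 242 (2021).

[EMP] D. Ebin, G. Misiołek, S. Preston, Singularities of the exponential map on the volume-preserving diffeomorphism group, *Geom. Funct. Anal.* 16 (2006).

[G] E. Grenier, On the nonlinear instability of Euler and Prandtl equations, *Comm. Pure Appl. Math.* 53 (2000).

[GL] D. Guo, X. Luo, Long time inviscid damping near Couette in Sobolev spaces, arXiv:2511.21583.

[GOM] R. Gould, T. O'Neil, J. Malmberg, Plasma wave echo, *Phys. Rev. Lett.* 19 (1967).

[HIZ] S. He, S. Iyer, W. Zhao, Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary, arXiv:2610.29975.

[IJ1] A. Ionescu, H. Jia, Inviscid damping near the Couette flow in a channel, *Comm. Math. Phys.* 374 (2020).

[IJ2] A. Ionescu, H. Jia, Non-linear inviscid damping near monotonic shear flows, *Acta Math.* 230 (2023).

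[LZ] Z. Lin, C. Zeng, Inviscid dynamical structures near Couette flow, *Arch. Ration. Mech. Anal.* 200 (2011).

[Lu] Y. Luo, Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold, arXiv:2611.25540.

[MZ] N. Masmoudi, W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel, *Ann. of Math.* 199 (2024).

[Mi] G. Misiołek, Stability of flows of ideal fluids and the geometry of the group of diffeomorphisms, *Indiana Univ. Math. J.* 42 (1993).

[WZZ] D. Wei, Z. Zhang, W. Zhao, Linear inviscid damping for a class of monotone shear flow in Sobolev spaces, *Comm. Pure Appl. Math.* 71 (2018).
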